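\documentclass[letterpaper,11pt]{article}
\usepackage{amsthm,amsmath,amssymb,mathtools,array,enumitem,changepage}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\rk}{\operatorname{rk}}
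\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hi}{\operatorname{h}}

\begin{document}

\title{Elimination over polycyclic group rings and\\ Subgroup Membership in abelian-by-polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Subgroup Membership is decidable in every finitely generated abelian-by-polycyclic group, uniformly in the group. The abelian-by-nilpotent case is a theorem of Romanovskii from 1980. Our result follows from an elimination theorem for group rings: given a virtually polycyclic group $Q$, an arbitrary subgroup $H$ and a submodule $I$ of $(\Z Q)^r$, one can compute generators of $I\cap(\Z H)^r$. The main case is that of a subgroup acting by units of a number field. We treat it by a structure theorem for modules and by a termination criterion, whose proof combines leading terms, the norm of the number field and a packing argument.
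\end{abstract}

\section{Introduction}

\subsection{Subgroup Membership in solvable groups}
\emph{Subgroup Membership}, or the \emph{generalized word problem}, for a group $G$ asks whether a given element of $G$ lies in a given finitely generated subgroup. Among solvable groups it is decidable for polycyclic groups (see~\cite{BCRS}). Romanovskii proved it decidable for finitely generated metabelian groups~\cite{Rom74}, and then for finitely generated abelian-by-nilpotent groups~\cite{Rom80}. Umirbaev~\cite{Umi} proved it undecidable for free solvable groups of derived length three.

The natural common generalization of the three positive results is the class of finitely generated \emph{abelian-by-polycyclic} groups. We use this term for groups $G$ with an abelian normal subgroup $M$ such that $G/M$ is virtually polycyclic. These groups have been central to the theory of infinite solvable groups since the work of Hall~\cite{Hall}. They are residually finite~\cite{Jat,Ros76}, and their word problem is decidable (see~\cite{BCM}). Finite quotients do not settle Subgroup Membership, however: already the subgroup $\Z\le\Z[1/2]$ of $\Z[1/2]\rtimes\Z$ is not closed in the profinite topology. To our knowledge, the problem has remained open for this class since Romanovskii's work. See~\cite{Mil} and~\cite[Chapter~9]{LR} for background.

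Our starting point is a recent paper of Dong~\cite{Dong}. It decides Subgroup Membership in wreath products of a finite group with $\Z^n$, by extending standard bases and variable elimination to non-abelian coefficients; see also~\cite{BD}. Among the directions proposed in~\cite[Section~5]{Dong} are to replace $\Z^n$ by a polycyclic group, and to find new classes of solvable groups with decidable Subgroup Membership. We keep the normal subgroup abelian, but allow an arbitrary module, an arbitrary extension and an arbitrary virtually polycyclic quotient.

\begin{theorem}\label{thm:group}
Subgroup Membership is (uniformly) decidable in finitely generated abelian-by-polycyclic groups.
\end{theorem}

Uniformity means that the group is part of the input, in the format described in Section~\ref{sec:group}. The word ``polycyclic'' cannot be replaced by ``metabelian'', by Umirbaev's theorem. Nor can ``abelian'' be replaced by ``nilpotent of class two'': there are uncountably many finitely generated centre-by-metabelian groups~\cite{Hall}, so some have an undecidable word problem. Table~\ref{tbl} summarizes the situation.

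\begin{table}[h!]
\centering
\begin{tabular}{|c|c||c|c|}
\hline
$M$ & $G/M$ & Subgroup Membership in $G$ & reference\\
\hline\hline
abelian & abelian & decidable & \cite{Rom74}\\ \hline
abelian & nilpotent & decidable & \cite{Rom80}\\ \hline
abelian & virtually polycyclic & \textbf{decidable} & \textbf{Theorem~\ref{thm:group}}\\ \hline
abelian & metabelian & undecidable in general & \cite{Umi}\\ \hline
nilpotent & abelian & undecidable in general & \cite{Hall}\\ \hline
\end{tabular}
\caption{\label{tbl}Finitely generated groups $G$ with a normal subgroup $M$.}
\end{table}

\subsection{Elimination over polycyclic group rings}
By a \emph{$Q$-module} we mean a left module over the group ring $\Z Q$. Let $H\le Q$. The \emph{elimination problem} for $(Q,H)$ takes as input a finitely presented $Q$-module $M$ and elements $y_1,\ldots,y_r\in M$. It asks for a finite generating set of the $H$-module of relations
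\[
\{(f_1,\ldots,f_r)\in(\Z H)^r \mid f_1y_1+\cdots+f_ry_r=0\},
\]
that is, for a presentation of $\Z Hy_1+\cdots+\Z Hy_r$. If $M=(\Z Q)^r/I$ and the $y_i$ are the standard generators, this is the problem of computing $I\cap(\Z H)^r$. For $Q=\Z^n$ and a coordinate subgroup $H$, it is the classical elimination of variables. Theorem~\ref{thm:group} follows quickly from:

\begin{theorem}\label{thm:elim}
There is an algorithm which, given a virtually polycyclic group $Q$ and any subgroup $H\le Q$, solves the elimination problem for $(Q,H)$.
\end{theorem}

The case $H=Q$ is due to Baumslag, Cannonito and Miller~\cite{BCM}. If $H$ is subnormal, one can remove one variable at a time. This suffices for nilpotent $Q$, where all subgroups are subnormal. For a typical instance beyond this case, let $t$ act on $M=\Z[X^{\pm},Y^{\pm}]^2$ by
\[
(tf)(X,Y)=U(X,Y)\cdot f(X^2Y,XY),\qquad U\in\mathrm{GL}_2(\Z[X^{\pm},Y^{\pm}]).
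\]
Then $M$ is a module over $Q=\langle X,Y\rangle\rtimes\langle t\rangle$. For $H=\langle t\rangle$, we are asked for all \emph{integer} linear relations among the vectors $t^jy_i$. Neither $X$ nor $Y$ can be eliminated separately. Moreover, $t$ distorts degrees exponentially, so it is not compatible with the degree filtration on which Gr\"obner elimination relies.

Relations can always be enumerated, and the difficulty is to know when all of them have been found. We reduce to \emph{plinth pairs}, where, modulo a normal subgroup $C\le H$, the group $Q$ is $\Z^n\rtimes\Z^k$ and $H$ is the factor $\Z^k$, acting by units of a number field. For such pairs we prove two results.
\begin{enumerate}[wide,nosep,label=\arabic*.]
\item \emph{A termination criterion} (Theorem~\ref{thm:criterion}). Under finitely checkable hypotheses, if the $\Z^k$-translates of a $C$-submodule are independent up to a computable radius, then they are all independent. The idea is that translates indexed by disjoint polytopes of a suitable shape have almost disjoint sets of leading terms.
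\item \emph{A structure theorem} (Theorem~\ref{thm:structure}). Every finitely generated $Q$-module has a finite filtration with factors of three types. The first type is handled by induction on the Hirsch length, the second is finitely generated over $H$, and the third is covered by the criterion.
\end{enumerate}
\smallskip

Several ingredients are adapted from other work. Plinths are due to Roseblade~\cite{Ros73}. The proof of the criterion uses Ruzsa's covering argument~\cite{Ruz} and a packing in the style of Ornstein and Weiss~\cite{OW}. Section~\ref{subsec:small} follows Bergman's argument on invariant ideals~\cite{Ber}, in the language of Bieri and Strebel~\cite{BS}; see~\cite{BG} for related invariants over crossed products. It also uses a module version of Willis's scale function~\cite{Wil} and of M\"oller's formula for it~\cite{Mol}.

\section{Preliminaries, canonical dimension, and cyclic extensions}\label{sec:prelim}

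We write $\hi(P)$ for the Hirsch length of $P$, and $\Ind_{P'}^PY=\Z P\otimes_{\Z P'}Y$ for induced modules. A group is \emph{poly-$\Z$} if it has a finite subnormal series with infinite cyclic factors. This property passes to subgroups, and every virtually polycyclic group has a poly-$\Z$ subgroup of finite index.

\subsection{Computing with polycyclic groups and their modules}
Groups and modules are given by finite presentations, and subgroups and submodules by finite generating sets. The algorithms in the next theorem are uniform in $Q$.

\begin{theorem}\label{thm:known}
Let $Q$ be virtually polycyclic.
\begin{enumerate}[nosep,label=(\roman*)]
\item \textup{\cite{BCRS}} One can decide membership in subgroups of $Q$, and compute their presentations, indices, Hirsch lengths, intersections and centralizers.
\item \textup{\cite{LW}} A product of two subgroups of $Q$ is closed in the profinite topology. Hence membership in double cosets is decidable.
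\item \textup{\cite{Hall,BCM}} The ring $\Z Q$ is Noetherian. Given a submodule of a finitely presented $Q$-module, one can decide membership in it and compute a presentation of it on its given generators.
\end{enumerate}
\end{theorem}

By (iii), kernels, images and cokernels of homomorphisms of $Q$-modules are computable. We record four ways of reducing the elimination problem.

\begin{observation}\label{obs:reduce}
Consider an instance $y_1,\ldots,y_r\in M$ of elimination for $(Q,H)$.
\begin{enumerate}[nosep,label=(\alph*)]
\item It suffices to find a finitely presented $H$-module $X$ and an injective homomorphism $X\to M$ whose image contains the $y_i$. Indeed, we can then apply Theorem~\ref{thm:known}(iii) in $X$.
\item If $H\le H'\le Q$, then the problem reduces to elimination for $(Q,H')$ and for $(H',H)$.
\item If $Q'\le Q$ has finite index, then the problem reduces to elimination for $(Q',H\cap Q')$. Indeed, $M$ has a computable presentation over $Q'$. Writing $H=\bigsqcup_j(H\cap Q')h_j$, the relations over $H$ among the $y_i$ are the relations over $H\cap Q'$ among the $h_jy_i$.
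\item If $M'\le M$ is a $Q$-submodule, then the problem reduces to one instance in $M/M'$ and one in $M'$. Namely, compute generators for the relations in $M/M'$, evaluate them in $M$ to get elements of $M'$, and compute the relations among these elements.
\end{enumerate}
\end{observation}

\subsection{Canonical dimension}
Let $P$ be poly-$\Z$. The \emph{grade} and the \emph{dimension} of a finitely generated $P$-module $Y\ne0$ are
\[
j(Y)\coloneqq\min\{i\mid\Ext^i_{\Z P}(Y,\Z P)\ne0\},\qquad \dim_PY\coloneqq\hi(P)+1-j(Y)\in\N.
\]
We put $\dim_P0=-\infty$. The dimension of an arbitrary module is the largest dimension of a finitely generated submodule. A non-zero module is \emph{pure} if all its non-zero submodules have the same dimension.

The ring $\Z P$ is an iterated skew Laurent extension of $\Z$, of global dimension $\hi(P)+1$. It is therefore \emph{Auslander regular}~\cite{Eks}, \cite[Chapter~III]{LVO}: for every finitely generated left or right module $Y$, all non-zero submodules of $\Ext^i(Y,\Z P)$ have grade at least $i$. We only need the following standard consequences.

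\begin{theorem}[{\cite[Section~1]{Bjo}, \cite[Section~4]{Lev}}]\label{thm:aus}
Let $Y\neq 0$ be a finitely generated $P$-module.
\begin{enumerate}[nosep,label=(\roman*)]
\item For every submodule $Y'$, we have $\dim_PY=\max(\dim_PY',\dim_PY/Y')$.
\item In a descending chain of submodules of $Y$, only finitely many factors have dimension $\dim_PY$.
\item $Y$ is pure if and only if $\Ext^i(\Ext^i(Y,\Z P),\Z P)=0$ for all $i\ne j(Y)$.
\item (Gabber's maximality principle, \textup{\cite[Theorem~1.14]{Bjo}}.) Suppose that $Y$ is contained in a pure module $M$ of dimension $\alpha$, not necessarily finitely generated. Among the finitely generated modules $Y'$ with $Y\le Y'\le M$ and $\dim_PY'/Y\le\alpha-2$, there is a largest one.
\end{enumerate}
\end{theorem}

Free resolutions and the modules $\Ext^i(Y,\Z P)$ are computable by Theorem~\ref{thm:known}(iii). Hence \emph{the dimension of a finitely presented module is computable, and its purity is decidable.}

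By (i) and (ii), the finitely generated modules of dimension at most $\alpha$, modulo those of smaller dimension, form an abelian category whose objects have finite length. We denote this length by $\len_\alpha$. It is additive on short exact sequences, and it vanishes exactly on modules of dimension less than $\alpha$. Dimension and length do not change when a module is twisted by an automorphism of~$P$.

A finitely generated module $Y$ of dimension $\alpha$ is \emph{critical} if all its proper quotients have smaller dimension. Equivalently, $Y$ is pure and $\len_\alpha Y=1$. The non-zero submodules of a critical module are critical, and any two of them intersect non-trivially. Every non-zero module has a critical submodule, and every non-zero finitely generated module has a critical quotient of the same dimension. Two critical modules of dimension $\alpha$ are \emph{similar} if they have isomorphic non-zero submodules. This means that they are isomorphic in the above category.

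Finally, let $P'\le P$. Since $\Z P$ is free over $\Z P'$, induction preserves the grade, so
\begin{equation}\label{eq:ind}
\dim_P\Ind_{P'}^PY=\dim_{P'}Y+\hi(P)-\hi(P').
\end{equation}
If $P'$ has finite index, then $\dim_{P'}Y=\dim_PY$ for every $P$-module $Y$, by Shapiro's lemma.

\subsection{Cyclic extensions}
Let $P=P'\rtimes\langle t\rangle$ be poly-$\Z$, with $t$ of infinite order, and write $\Ind$ for $\Ind_{P'}^P$. Induced modules are graded by $P/P'\cong\Z$. We will use the following remark several times.
\begin{itemize}[nosep]
\item[$(*)$] If $\iota$ and $\theta$ are injective graded maps of different degrees, then $\iota-\theta$ sends each non-zero element to an element with at least two non-zero homogeneous components.
\end{itemize}

\begin{lemma}\label{lem:cyclic}
Let $Y\ne0$ be a $P$-module generated by a finitely generated $P'$-submodule $Y_0$. Put $Y_d=Y_0+tY_0+\cdots+t^dY_0$ and $\beta=\dim_{P'}Y_0=\dim_{P'}Y$.
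\begin{enumerate}[nosep,label=(\roman*)]
\item For large $d$, the sequence $0\to\Ind Y_{d-1}\xrightarrow{\iota-\theta}\Ind Y_d\to Y\to0$ is exact, where $\iota(g\otimes y)=g\otimes y$ and $\theta(g\otimes y)=gt^{-1}\otimes ty$.
\item If $\dim_{P'}Y_d/Y_{d-1}=\beta$ for all $d\ge1$, then $\dim_PY=\beta+1$. Otherwise $\dim_PY=\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The map $\iota-\theta$ is injective by $(*)$. In its cokernel we have $t^i\otimes y=1\otimes t^iy$ for $y\in Y_0$ and $0\le i\le d$, so this cokernel is a quotient of $\Ind Y_0$. The kernel of $\Ind Y_0\to Y$ is finitely generated, so for large $d$ it is generated by elements $\sum_{i=0}^dt^i\otimes y_i$. These vanish in the cokernel of $\iota-\theta$.

(ii) Take $d$ large. In the first case, \eqref{eq:ind} gives $\len_{\beta+1}\Ind Y_d>\len_{\beta+1}\Ind Y_{d-1}$, so $\dim_PY=\beta+1$.

Consider the second case. As $t$ maps $Y_i/Y_{i-1}$ onto $Y_{i+1}/Y_i$, the modules $Y_d$, $Y_{d-1}$ and $tY_{d-1}$ have the same length. So the cokernels of $\iota$ and $\theta$ have dimension at most $\beta$, and comparing lengths in (i) gives $\dim_PY\le\beta$. Let $j$ be the grade of $\Ind Y_d$. Then $\iota$ and $\theta$ induce injective graded maps $\Ext^j(\Ind Y_d,\Z P)\to\Ext^j(\Ind Y_{d-1},\Z P)$. The target is non-zero, so by $(*)$ their difference is not surjective. Hence $\Ext^{j+1}(Y,\Z P)\ne0$, and $\dim_PY\ge\beta$.
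\end{proof}

The first consequence is the known subnormal case of elimination (cf.~\cite{Rom80,BCM}). We include a proof for completeness.

\begin{lemma}\label{lem:normal}
Elimination is uniformly solvable for pairs $(P,P')$ where $P'$ is normal in $P$, and both $P$ and $P/P'$ are poly-$\Z$.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:reduce}(b) we may assume $P=P'\rtimes\langle t\rangle$. Enumerate the finitely presented $P'$-modules $V$, submodules $U\le V$, and injective additive maps $\vartheta\colon U\to V$ satisfying $\vartheta(py)=tpt^{-1}\vartheta(y)$ for $p\in P'$. By $(*)$, the module $V$ embeds in the cokernel of
\[
\Ind U\to\Ind V,\qquad g\otimes y\mapsto g\otimes y-gt^{-1}\otimes\vartheta(y).
\]
Search for such data together with an isomorphism from this cokernel to the input module, such that the image of $V$ contains the input elements. The search succeeds by Lemma~\ref{lem:cyclic}(i). We conclude by Observation~\ref{obs:reduce}(a).
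\end{proof}

We do not know how to compute lengths exactly, but an upper bound will be enough.

\begin{lemma}\label{lem:bound}
Given a poly-$\Z$ group $P$ and a finitely presented $P$-module $Y$ of dimension at most $\alpha$, one can compute an upper bound for $\len_\alpha Y$.
\end{lemma}
\begin{proof}
We may assume $\dim_PY=\alpha$, and we use induction on $\hi(P)$. For trivial $P$, the length is the rank of $Y$ or its composition length. Let $P=P'\rtimes\langle t\rangle$. By Lemma~\ref{lem:cyclic}(ii), we have $\dim_{P'}Y\le\alpha$. Moreover, after replacing $Y_0$ by some $Y_d$, both modules $(Y_0+t^{\pm1}Y_0)/Y_0$ have dimension at most $\alpha-1$. Such a $Y_0$ can be found using Lemma~\ref{lem:normal}. Let $b$ be the sum of the values of $\len_{\alpha-1}$ on these two modules. By induction, it suffices to prove
\[
\len_\alpha Y\le\len_\alpha Y_0+b,
\]
where the lengths on the right are over $P'$.

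Put $Y^d=\sum_{|i|\le d}t^iY_0$. Then $\len_\alpha Y^d=\len_\alpha Y_0$ and $\len_{\alpha-1}(Y^d/Y^0)\le bd$. Take a finite chain of $P$-submodules of $Y$ whose factors have dimension $\alpha$, and give each factor $V$ the induced filtration $(V^d)$. At most $\len_\alpha Y_0$ of the factors have $\dim_{P'}V=\alpha$. By Lemma~\ref{lem:cyclic}(ii), each other factor has $\dim_{P'}V=\alpha-1$ and $\len_{\alpha-1}(V^d/V^0)\ge d-O(1)$. These lengths add up to at most $bd$, so there are at most $b$ such factors.
\end{proof}

\section{Modules over plinth pairs}\label{sec:plinth}

This section contains the main arguments. Sections~\ref{subsec:setup} and~\ref{subsec:initial} set up substitutes for reduction rules and for leading terms. Section~\ref{subsec:criterion} proves the termination criterion. Sections~\ref{subsec:dependent} and~\ref{subsec:small} analyse the modules to which the criterion does not apply, and Section~\ref{subsec:structure} assembles the structure theorem.

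\subsection{Plinth pairs and reducers}\label{subsec:setup}
The following pairs are the basic examples of non-subnormal subgroups.

\begin{definition}\label{def:plinth}
A \emph{plinth pair} is a poly-$\Z$ group $Q$ with a subgroup $H$, together with normal subgroups $C\le K$ of $Q$, such that:
\begin{enumerate}[nosep,label=(\roman*)]
\item $Q=KH$ and $K\cap H=C$;
\item $K/C\cong\Z^n$ and $H/C\cong\Z^k$ with $k\ge1$, and $H/C$ acts faithfully on $K/C$;
\item every finite index subgroup of $H/C$ acts irreducibly on $(K/C)\otimes\Q$.
\end{enumerate}
\end{definition}

Fix a plinth pair. The algebra generated by $H/C$ in $\operatorname{End}((K/C)\otimes\Q)$ is a number field $\K$ of degree $n$. So we can identify $K/C$ with an additive group $A$ of algebraic integers of $\K$, on which a basis $t_1,\ldots,t_k$ of $H/C$ acts by multiplicatively independent units $\mu_1,\ldots,\mu_k$. We write the elements of $\Gamma\coloneqq Q/C$ as monomials $x^at^u$ with $a\in A$ and $u\in\Z^k$. Then
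\begin{equation}\label{eq:mult}
x^at^u\cdot x^bt^w=x^{a+\mu^ub}\,t^{u+w},\qquad\text{where }\mu^u=\mu_1^{u_1}\cdots\mu_k^{u_k}.
\end{equation}
For $J\subseteq\{1,\ldots,k\}$, let $Q_J$ be the preimage in $Q$ of $x^At^{\Z^J}$. It is a normal subgroup, and $Q_\emptyset=K$.

Order $\Z^k$ by the sum of the coordinates, breaking ties lexicographically, and fix a translation-invariant total order on $A$. Declare $x^at^u<1$ if $u<0$, or if $u=0$ and $a<0$. Declaring $g<g'$ when $g'^{-1}g<1$ gives a total order on $\Gamma$ that is invariant under left multiplication.

\smallskip
\emph{Throughout this section we fix $\alpha\in\N$, and all modules have dimension at most $\alpha$ over $C$.} We write $\len$ for $\len_\alpha$ over $C$, and critical $C$-modules are understood to have dimension $\alpha$.

The group $\Gamma$ acts on the set of $C$-submodules of any $Q$-module, preserving lengths. For $D\subseteq\Gamma$ we put $DV\coloneqq\sum_{g\in D}gV$. We write
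\[
V\preceq V'\quad\text{if}\quad\dim_C\,(V+V')/V'<\alpha.
\]
This relation is transitive, and it is compatible with sums and with the action of $\Gamma$. If $V$ is finitely generated and $V\preceq\sum_iV_i$, then finitely many of the $V_i$ suffice. If $W$ is critical, then $W\preceq V$ just means $W\cap V\ne0$.

\begin{definition}
Let $C\le P\le Q$, and let $V$ be a finitely generated $C$-submodule of a $Q$-module.
\begin{enumerate}[nosep,label=(\roman*)]
\item A $P$-module is \emph{$P$-regular} if it is pure over $P$, of the largest possible dimension $\alpha+\hi(P/C)$.
\item A \emph{reducer} for $V$ is a finite set $Z\subseteq\{g\in\Gamma\mid g<1\}$ such that $V\preceq ZV$.
\item Let $0\le m<k$. An \emph{$m$-system} for $V$ is a family of reducers $Z_I\subseteq Q_I/C$ for $V$, one for each subset $I\subseteq\{1,\ldots,k\}$ of size $m+1$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
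Let $C\le P\le Q$.
\begin{enumerate}[nosep,label=(\roman*)]
\item If $W$ is a critical $C$-module, then $\Ind_C^PW$ is a critical $P$-module.
\item A $P$-module $M$ is $P$-regular if and only if it is pure of dimension $\alpha$ over $C$, and the sum $\sum_{g\in P/C}gW$ is direct for every critical $C$-submodule $W\le M$.
\item If $W$ is critical and $\sum_{g\in P/C}gW$ is not direct, then there is a finite non-empty set $D\subseteq P/C$ with $gW\preceq(D\setminus\{g\})W$ for all $g\in D$. In particular, $W$ has a reducer contained in $P/C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $Y$ be a non-zero submodule of $\Ind_C^PW=\bigoplus_{g\in P/C}g\otimes W$. Take a minimal finite set $D$ such that $Y_0\coloneqq Y\cap\bigoplus_{g\in D}g\otimes W$ is non-zero. After translating, $\max D=1$. By minimality, every non-zero element of $Y_0$ has support $D$. So $Y_0$ embeds in $W$, and every non-zero element of $gY_0$ has $g$ as the largest point of its support. Hence $Y$ contains $\bigoplus_ggY_0\cong\Ind_C^PY_0$. By~\eqref{eq:ind}, this module has the same dimension and length over $P$ as $\Ind_C^PW$. So the quotient by $Y$ has smaller dimension.

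(ii) For a $C$-submodule $W\le M$, the module $\Z PW$ is a quotient of $\Ind_C^PW$, and it is a proper quotient exactly when the sum is not direct. Both implications now follow from (i) and~\eqref{eq:ind}.

(iii) Take a minimal $D$ such that $\sum_{g\in D}gW$ is not direct. Then each summand meets the sum of the others. For $g=\max D$, the set $g^{-1}(D\setminus\{g\})$ is a reducer.
\end{proof}

Reducers give upper bounds for lengths. For a finite set $D\subseteq\Gamma$, additivity gives
\begin{equation}\label{eq:terms}
\len DV=\sum_{g\in D}\len\big(gV/(gV\cap D_{<g}V)\big),\qquad D_{<g}\coloneqq\{g'\in D\mid g'<g\}.
\end{equation}
Each term is at most $\len V$. The term of $g$ vanishes if $gZ\subseteq D$ for some reducer $Z$.

\subsection{Initial sets}\label{subsec:initial}
A finite-dimensional space of polynomials has as many leading monomials as its dimension. The next proposition provides the same tool in regular modules. It is used only in proofs, and need not be effective.

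\begin{proposition}\label{prop:initial}
Let $C\le P\le Q$, and let $M$ be a countable $P$-regular module. There is a set $\Omega$ with a free action of $P/C$, and a finite set $\ini(V)\subseteq\Omega$ for each finitely generated $C$-submodule $V\le M$, such that
\[
\#\ini(V)=\len V,\qquad V\le V'\implies\ini(V)\subseteq\ini(V'),\qquad\ini(gV)=g\ini(V)\ \text{ for }g\in P/C.
\]
\end{proposition}
\begin{proof}
In the first two steps we assume that $M$ is finitely generated over $P$.

\textbf{Step 1.} We find a critical $C$-module $U$ and a non-zero homomorphism $M\to\Ind_C^PU$.

Let $X$ be a finitely generated $C$-submodule that generates $M$, and put $s=\len X\geq 1$. The kernel of $\Ind_C^PX\to M$ is generated by a $C$-submodule $L$ supported on a finite non-empty set $E\subseteq P/C$. Since $P/C$ is amenable, it has a finite subset $D$ with $\#(DE^{-1}E)<(1+1/s)\#D$. The $C$-module
\[
U_0\coloneqq M\Big/\sum_{g\notin D}gX
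\]
is the quotient of $\bigoplus_{g\in D}g\otimes X$ by the projection of $DE^{-1}L$. Take a critical submodule $W\le X$. By Lemma~\ref{lem:regular}(ii), the modules $DE^{-1}L$ and $\bigoplus_{g\in D}g\otimes W$ intersect trivially. Both are supported on $DE^{-1}E$, so
\[
\len(DE^{-1}L)\le s\,\#(DE^{-1}E)-\#D<s\,\#D.
\]
Hence $\len U_0>0$, and $U_0$ has a critical quotient $U$. The projection $\pi\colon M\to U$ vanishes on $gX$ for $g\notin D$. Therefore $y\mapsto\sum_gg\otimes\pi(g^{-1}y)$, where $g$ runs over a transversal of $C$ in $P$, is a well-defined non-zero $P$-homomorphism $M\to\Ind_C^PU$.

\textbf{Step 2.} By Lemma~\ref{lem:regular}(i), the kernel of this homomorphism has smaller length over $P$ than $M$. It is either zero or $P$-regular. Iterating, we obtain a chain $M=M_1>\cdots>M_{q+1}=0$ and embeddings $M_i/M_{i+1}\to\Ind_C^PU_i$ with $U_i$ critical. Let $\Omega=\{1,\ldots,q\}\times P/C$. Define the \emph{leading position} of $y\in M_i\setminus M_{i+1}$ to be $(i,g)$, where $g$ is the largest point in the support of the image of $y$. Let $\ini(V)$ be the set of leading positions of the non-zero elements of $V$.

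This is monotone in $V$. It is equivariant because the order is left-invariant. Filtering $V$ by leading position gives a finite chain with one non-zero factor for each $(i,g)\in\ini(V)$. That factor embeds in $g\otimes U_i$, so it has length one. Thus $\#\ini(V)=\len V$.

\textbf{Step 3.} In general, $M$ is an ascending union of finitely generated $P$-regular modules $M^{(j)}$. Let $(\Omega^{(j)},\ini^{(j)})$ be the data given by Step~2. Let $\Omega$ be the ultraproduct of the $\Omega^{(j)}$ along a non-principal ultrafilter, and let $\ini(V)$ be the ultraproduct of the sets $\ini^{(j)}(V)$. For large $j$, these sets are defined and all have size $\len V$. So the three properties, and the freeness of the action, pass to the ultraproduct.
\end{proof}

\subsection{A termination criterion}\label{subsec:criterion}
Like Buchberger's criterion, the following theorem replaces infinitely many conditions by a finite test.

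\begin{theorem}[Termination criterion]\label{thm:criterion}
Given a plinth pair, an integer $s\ge1$, a set $J\subseteq\{1,\ldots,k\}$ of size $m<k$, and a finite family $(Z_I)$ of finite subsets of $\Gamma$, one can compute an integer $d_0\geq 1$ with the following property. Let $V$ be a finitely generated $C$-submodule of a $Q$-module, and suppose that:
\begin{enumerate}[nosep,label=(\roman*)]
\item $\len V\le s$, and $(Z_I)$ is an $m$-system for $V$;
\item the sum $\sum_{u\in\{-d_0,\ldots,d_0\}^k}t^uV$ is direct, and the $Q_J$-module that it generates is $Q_J$-regular.
\end{enumerate}
Then the sum $\sum_{u\in\Z^k}t^uV$ is direct.
\end{theorem}

In this subsection, \emph{all constants, including those implied by $O(\cdot)$, are computable from the plinth pair, $s$, $J$ and $(Z_I)$.} They do not otherwise depend on the modules.

Let $\lambda$ run over the $n$ embeddings $\K\to\mathbb C$. For $a\in\K$ and $u\in\R^k$, define
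\[
\|a\|\coloneqq\max_\lambda|\lambda(a)|,\qquad\nu(u)\coloneqq\max_\lambda\sum_{i=1}^ku_i\log|\lambda(\mu_i)|.
\]
Thus $\|\mu^u\|=\exp\nu(u)$ for $u\in\Z^k$. The function $\nu$ is subadditive and positively homogeneous, and it can be evaluated to any precision. By Dirichlet's unit theorem, the vectors $(\log|\lambda(\mu_i)|)_\lambda$ are linearly independent over $\R$, and each has coordinate sum zero. Hence $\nu(u)>0$ for $u\ne0$, and $\Pi\coloneqq\{\nu\le1\}$ is a bounded polytope with $0$ in its interior. Put
\[
A(\rho)\coloneqq\{a\in A\mid\|a\|\le\rho\},\qquad B(\ell)\coloneqq\{u\in\Z^k\mid\nu(u)\le\ell\}.
\]
These are the lattice points in dilates of two fixed convex bodies. So there is a constant $v_A>0$ such that, with $v=\vol\Pi$, we have for all real $\rho,\ell\ge1$
\begin{equation}\label{eq:count}
\#A(\rho)=v_A\rho^n+O(\rho^{n-1}),\qquad\#B(\ell)=v\ell^k+O(\ell^{k-1}).
\end{equation}

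We need two estimates for the module $x^{A(\rho)}t^{B(\ell)}V$. The first has an almost optimal radius $\rho$, and the second has the better exponent.

\begin{lemma}\label{lem:growth}
There is an integer constant $\kappa\ge1$ such that, if $V$ satisfies condition (i) of Theorem~\ref{thm:criterion}, then for all $\ell\ge1$
\[
\frac{\len\big(x^{A(\rho)}t^{B(\ell)}V\big)}{\#A(\rho)}=
\begin{cases}
O(\ell^{k-1})&\text{for }\rho=\ell\exp(\ell),\\
O(\ell^{m})&\text{for }\rho=\exp(\kappa\ell).
\end{cases}
\]
\end{lemma}
\begin{proof}
We count the non-zero terms in~\eqref{eq:terms}. For the first estimate, let $D=x^{A(\rho)}t^{B(\ell)}$, and let $Z$ be any of the reducers $Z_I$. There is at least one, as $m<k$. By~\eqref{eq:mult}, an element $g=x^at^u\in D$ satisfies $gZ\subseteq D$ unless $\nu(u)>\ell-O(1)$ or $\|a\|>\rho-O(\exp\ell)$. By~\eqref{eq:count}, each exception concerns a fraction $O(1/\ell)$ of $D$. This gives the first estimate.

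For the second, take an integer $L=O(\ell)$ such that $B(\ell)$ is contained in the simplex
\[
\Delta=\{u\in\Z^k\mid u_1,\ldots,u_k\ge-L,\ u_1+\cdots+u_k\le L\}.
\]
Choose $\kappa\ge k$, independent of $\ell$, such that $\nu\le(\kappa-k)\ell$ on $\Delta$. Let $D=x^{A(\rho)}t^\Delta$, and let $c$ bound $|w_i|$ for all elements $x^bt^w$ of the reducers. All but $O(\ell^m)$ points $u\in\Delta$ satisfy $u_i\ge-L+c$ for all $i$ in some set $I$ of size $m+1$. Take such a point $u$, and let $x^bt^w\in Z_I$. Then $u+w\in\Delta$, because $w\in\Z^I$ and $w_1+\cdots+w_k\le0$. Also $\|\mu^ub\|=O(\rho/\ell^k)$. Hence $x^at^uZ_I\subseteq D$ for all but a fraction $O(\ell^{-k})$ of the elements $a\in A(\rho)$. As $\#\Delta=O(\ell^k)$, the number of non-zero terms is $O(\ell^m)\cdot\#A(\rho)$.
\end{proof}

We now show that distant families of translates have few leading positions in common. Put
\[
V(u,\ell)\coloneqq t^{u+B(\ell)}V,\qquad f(\ell)\coloneqq\len V(0,\ell)=\len V(u,\ell),\qquad c_0\coloneqq n(\kappa+2).
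\]

\begin{lemma}[Overlap]\label{lem:overlap}
Let $M$ be a countable $Q$-module that is $Q_J$-regular, and take initial sets for $P=Q_J$. Let $V\le M$ satisfy condition (i) of Theorem~\ref{thm:criterion}. For $u,u'\in\Z^k$ and $1\le\ell'\le\ell$, we have
\[
\#\big(\ini V(u,\ell)\cap\ini V(u',\ell')\big)=
\begin{cases}
O\big(\sqrt{\ell^{k-1}f(2\ell')}\big)&\text{if }\nu(u'-u)>\ell+\log\ell+c_0\ell',\\[2pt]
O\big(\sqrt{\ell^{m}f(2\ell')}\big)&\text{if }\nu(u'-u)>c_0\ell.
\end{cases}
\]
\end{lemma}
\begin{proof}
Write $\Lambda=\ini V(u,\ell)$ and $\Lambda'=\ini V(u',\ell')$. Let $\rho=\ell\exp(\ell)$ in the first case and $\rho=\exp(\kappa\ell)$ in the second. In both cases let $\rho'=\exp(\kappa\ell')$.

\textbf{Step 1.} We cover $\Lambda$ and $\Lambda'$ by few \emph{clusters}. Take a maximal family $\omega_1,\ldots,\omega_r\in\Lambda$ such that the sets $x^{\mu^uA(\rho)}\omega_i$ are pairwise disjoint. These sets have size $\#A(\rho)$, and they lie in the initial set of
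\[
x^{\mu^uA(\rho)}V(u,\ell)=t^u\,x^{A(\rho)}t^{B(\ell)}V.
\]
By Lemma~\ref{lem:growth}, we have $r=O(\ell^{k-1})$ in the first case and $r=O(\ell^m)$ in the second. By maximality, $\Lambda$ is covered by the $r$ clusters $x^{\mu^uA(2\rho)}\omega_i$. Likewise, $\Lambda'$ is covered by $r'=O(\ell'^m)$ clusters $x^{\mu^{u'}A(2\rho')}\omega'_j$.

\textbf{Step 2.} A cluster of $\Lambda$ and a cluster of $\Lambda'$ share at most one point. Otherwise, since the action is free, there is a non-zero $b\in A(4\rho')$ with $\mu^{u'}b\in\mu^uA(4\rho)$. The norm of $b$ is a non-zero integer, so $|\lambda(b)|\ge(4\rho')^{1-n}$ for every $\lambda$. Therefore
\[
4\rho\ge\|\mu^{u'-u}b\|\ge\exp(\nu(u'-u))\cdot(4\rho')^{1-n}.
\]
This gives $\nu(u'-u)\le\log\rho+(n-1)\kappa\ell'+2n$, which contradicts the hypothesis in both cases.

\textbf{Step 3.} Each orbit $\mathcal O\subseteq\Omega$ of the group $x^A$ contains at most $q=O(f(2\ell')/\ell'^m)$ points of $\Lambda'$. Indeed, for $w\in B(\ell')\cap\Z^J$, the sets $t^w(\Lambda'\cap\mathcal O)$ lie in distinct orbits of $x^A$, by freeness. They are all contained in $\ini V(u',2\ell')$, which has size $f(2\ell')$. Finally, $\ell'^m=O(\#(B(\ell')\cap\Z^J))$.

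\textbf{Step 4.} Let $r_{\mathcal O}$ and $r'_{\mathcal O}$ be the numbers of clusters of $\Lambda$ and of $\Lambda'$ contained in $\mathcal O$. By Steps~2 and~3 and the Cauchy--Schwarz inequality,
\[
\#(\Lambda\cap\Lambda')\le\sum_{\mathcal O}\min(r_{\mathcal O}r'_{\mathcal O},\,q)\le\sum_{\mathcal O}\sqrt{r_{\mathcal O}r'_{\mathcal O}\,q}\le\sqrt{rr'q}=O\big(\sqrt{r\,f(2\ell')}\big).\qedhere
\]
\end{proof}

In the first separation condition, the coefficient of $\ell$ is exactly one. So a small copy of $\Pi$ may be placed very near a large one, and this lets us fill almost all of $2\Pi$.

\begin{lemma}[Packing]\label{lem:packing}
One can compute points $p_1,\ldots,p_N\in\Q^k$ and rationals $\frac12\ge r_1\ge\cdots\ge r_N>0$ such that
\[
\nu(p_j)+r_j<2\ \text{ for all }j,\qquad\nu(p_j-p_i)>r_i+c_0r_j\ \text{ for }i<j,\qquad\sum_jr_j^k>2^k-\frac1{2s}.
\]
\end{lemma}
\begin{proof}
The inequalities are strict, so a solution can be found by enumeration if one exists. Fix an integer $c_1\geq 1$ with $\nu(c_1w)>1+c_0$ for all non-zero $w\in\Z^k$. Suppose that a family, possibly empty, satisfies the first two conditions, and that $\epsilon\coloneqq2^k-\sum_jr_j^k$ is positive. The open set $\{\nu<2\}\setminus\bigcup_j(p_j+r_j\Pi)$ has volume at least $\epsilon v$. So it contains a finite union $F$ of closed cubes with $\vol F>\epsilon v/2$.

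For a small rational $r>0$, add to the family all points of $F\cap c_1r\Z^k$, each with radius $r$. If $r$ is small enough, the first two conditions still hold, by the compactness of $F$ and the choice of $c_1$. Moreover, $\sum_jr_j^k$ grows by at least $\epsilon v/(2c_1^k)$. So $\epsilon$ shrinks by a fixed factor, and finitely many rounds suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We may assume that $V$ generates the ambient $Q$-module. The sum of its $Q_J$-submodules of dimension less than $\alpha+n+m$ is a $Q$-submodule, since $Q_J$ is normal. Let $M$ be the quotient by this submodule. By (ii), the module $M$ is $Q_J$-regular, and the direct sum in (ii) embeds in it. Condition (i) persists, and it suffices to prove the conclusion in $M$. As $M$ is pure over $C$, a finite sum of translates of $V$ is direct exactly when their lengths add up.

Suppose that the conclusion fails. Let $d\geq 1$ be the least integer such that $f(d)<\len V\cdot\#B(d)$. We will bound $d$ by a constant $d_1$. The theorem then follows by choosing $d_0$ with $B(d_1)\subseteq\{-d_0,\ldots,d_0\}^k$.

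\textbf{Step 1.} We bound $f(2d)$ from above. In~\eqref{eq:terms} for $D=t^{B(d)}$, the term of some element $t^{u_0}$ is at most $\len V-1$. For every $u\in B(d)$ we have $u+B(d)\subseteq B(2d)$. So in~\eqref{eq:terms} for $D=t^{B(2d)}$, the term of $t^{u+u_0}$ is also at most $\len V-1$. Hence
\begin{equation}\label{eq:upper}
f(2d)\le\len V\cdot\#B(2d)-\#B(d)=(2^k\len V-1)\,vd^k+O(d^{k-1}).
\end{equation}

\textbf{Step 2.} We bound $f(2d)$ from below. Take the packing of Lemma~\ref{lem:packing}. Put $\ell_j=r_jd$, and let $u_j\in\Z^k$ be obtained by rounding $dp_j$. If $d$ exceeds a suitable constant, then
\[
1\le\ell_j\le d-1,\qquad u_j+B(\ell_j)\subseteq B(2d),\qquad\nu(u_j-u_i)>\ell_i+\log\ell_i+c_0\ell_j\ \text{ for }i<j.
\]
The sets $\ini V(u_j,\ell_j)$ lie in $\ini V(0,2d)$. By the minimality of $d$, they have size $\len V\cdot\#B(\ell_j)$. By the first case of Lemma~\ref{lem:overlap} and the trivial bound $f(2\ell_j)=O(d^k)$, any two of them share $O(d^{k-1/2})$ points. Their number $N$ is a constant, and $\len V\le s$, so
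\begin{equation}\label{eq:lower}
f(2d)\ge\len V\cdot vd^k\sum_jr_j^k-O(d^{k-1/2})\ge\Big(2^k\len V-\frac12\Big)vd^k-O(d^{k-1/2}).
\end{equation}
Together, \eqref{eq:upper} and~\eqref{eq:lower} give $vd^k/2=O(d^{k-1/2})$, which bounds $d$ by a constant.
\end{proof}

\subsection{Dependent translates}\label{subsec:dependent}
The overlap lemma also shows that one dependence among the translates by $H$ forces independence in the direction of $K$. In the rest of Section~\ref{sec:plinth}, constants need not be computable.

\begin{proposition}\label{prop:dependent}
Let $M$ be a countable $Q$-module that is $Q_J$-regular, where $\#J=m<k$. Let $W\le M$ be a critical $C$-submodule that has an $m$-system, and put $X=\Z HW$. If the sum $\sum_{u\in\Z^k}t^uW$ is not direct, then the sum $\sum_{a\in NA}x^aX$ is direct for some integer $N\ge1$.
\end{proposition}
\begin{proof}
Let $f(\ell)=\len t^{B(\ell)}W$.

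\textbf{Step 1.} We show that $f(\ell)=O(\ell^m)$. The sets $\Delta_L=\{u\in\N^k\mid u_1+\cdots+u_k\le L\}$ are initial segments of $\N^k$. So in~\eqref{eq:terms} for $D=t^{\Delta_L}$, the term of $t^u$ does not depend on $L$. It equals $0$ or $1$, and the set of $u$ where it vanishes is stable under adding elements of $\N^k$. Thus $\len t^{\Delta_L}W$ is the Hilbert function of a monomial ideal, and it agrees for large $L$ with a non-zero polynomial, say of degree $m'$. It follows that $f(\ell)/\ell^{m'}$ stays between two positive constants. By Lemma~\ref{lem:regular}(iii), $W$ has a reducer in $H/C$. So~\eqref{eq:terms} gives $f(\ell)=O(\ell^{k-1})$, that is, $m'<k$.

Suppose that $m'>m$. Fix an integer $c\geq 1$ with $\nu(cw)>c_0$ for all non-zero $w\in\Z^k$. For integers $p,\ell\ge1$, the $p^k$ sets $c\ell w+B(\ell)$ with $w\in\{1,\ldots,p\}^k$ lie in $B(c'p\ell)$, for a constant $c'$. The second case of Lemma~\ref{lem:overlap} gives
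\[
f(c'p\ell)\ge p^kf(\ell)-p^{2k}\,O\big(\ell^{(m+m')/2}\big).
\]
Dividing by $\ell^{m'}$ and letting $\ell\to\infty$, we obtain $p^k=O(p^{m'})$ for all $p$. This contradicts $m'<k$.

\textbf{Step 2.} The set $\Lambda\coloneqq\bigcup_\ell\ini(t^{B(\ell)}W)$ is invariant under $t^{\Z^J}$. If $\ini(t^{B(\ell_0)}W)$ meets $q$ orbits of this group, then $f(\ell_0+\ell)\ge q\cdot\#(B(\ell)\cap\Z^J)$ for all $\ell$. By Step~1, the number $q$ is bounded independently of $\ell_0$. So $\Lambda$ consists of finitely many orbits, with representatives $\omega_1,\ldots,\omega_q$.

Suppose that $x^a\Lambda$ meets $\Lambda$, say $x^at^w\omega_i=t^{w'}\omega_j$. Then $\omega_j=x^{\mu^{-w'}a}\,t^{w-w'}\omega_i$. Since the action is free, $\mu^{-w'}a$ is determined by $(i,j)$, so it lies in a fixed finite set $F\subset A$. Choose $N$ with $NA\cap F\subseteq\{0\}$. As $NA$ is stable under the units $\mu^w$, the sets $x^a\Lambda$ with $a\in NA$ are pairwise disjoint. Hence the lengths of the modules $x^at^{B(\ell)}W$ with $a\in NA$ add up in every finite sum. Since $M$ is pure over $C$, their sum is direct. This holds for every $\ell$, which proves the proposition.
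\end{proof}

\subsection{Modules that are small over $K$}\label{subsec:small}
We turn to modules that are not $K$-regular. For a critical $K$-submodule $Y$ of a $Q$-module, consider the subgroup
\[
T(Y)\coloneqq\{u\in\Z^k\mid t^uY\text{ is similar to }Y\text{ as a $K$-module}\}.
\]
It does not change when $Y$ is replaced by a non-zero submodule.

\begin{proposition}\label{prop:small}
Let $Y$ be a critical $K$-submodule of a $Q$-module. Suppose that $Y$ is pure of dimension $\alpha$ over $C$, that $\dim_KY<\alpha+n$, and that $T(Y)$ has finite index in $\Z^k$. Then some non-zero $K$-submodule of $Y$ is finitely generated over $C$.
\end{proposition}
\begin{proof}
For a $C$-module that is not finitely generated, let $\len$ denote the supremum of the lengths of its finitely generated submodules.

\textbf{Step 1.} Following Bergman~\cite{Ber}, we find a non-zero $K$-submodule of $Y$ of finite length over $C$. For a critical $C$-submodule $W\le Y$, define the open cone
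\[
\Sigma(W)\coloneqq\Big\{\xi\in\Hom(A,\R)\ \Big|\ W\preceq\sum_{\xi(a)>0}x^aW\Big\}.
\]

\begin{adjustwidth}{3mm}{3mm}
\textbf{Claim.} If $W'\le x^AW$ is critical, then $\Sigma(W)\subseteq\Sigma(W')$.
\smallskip

\noindent$\blacktriangleright$
Let $\xi\in\Sigma(W)$, so that $W\preceq x^FW$ for a finite set $F\subset A$ on which $\xi>0$. Take a rational polyhedral cone contained in $\{\xi\ge0\}$ that has $F$ in its interior, and let $S$ be its intersection with $A$. For each $a\in A$, we have $a+z_1+\cdots+z_j\in S$ for all large $j$ and all $z_i\in F$. Iterating $W\preceq x^FW$ therefore gives $x^AW\preceq x^SW$.

The monoid $S$ is finitely generated. So the subring of $\Z K$ spanned by the preimage of $x^S$ is Noetherian, by Hilbert's basis theorem for skew polynomial rings. The module $x^SW$ is finitely generated over this subring. Fix $z\in F$. The ascending chain of submodules $x^{S-jz}W'\cap x^SW$ stabilizes. Since $x^{S-jz}W'\preceq x^SW$ for all $j$, it follows that $x^{-(j+1)z}W'\preceq x^{S-jz}W'$ for large $j$. Thus $W'\preceq x^{S+z}W'$, and $\xi\in\Sigma(W')$.
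\hfill$\blacktriangleleft$
\end{adjustwidth}
\smallskip

Any two non-zero $K$-submodules of $Y$ intersect non-trivially. So by the claim, the union $\Sigma\coloneqq\bigcup_W\Sigma(W)$ is directed, and it depends only on the similarity class of $Y$. Hence $\Sigma$ is invariant under $T(Y)$.

Since $\dim_KY<\alpha+n$, the sum $\sum_ax^aW$ is not direct. Lemma~\ref{lem:regular}(iii) gives a finite set $D\subset A$ with $x^aW\preceq x^{D\setminus\{a\}}W$ for all $a\in D$. If $\xi$ is injective on $D$, then taking the point $a\in D$ that minimizes $\xi$ shows that $\xi\in\Sigma$. So the complement of $\Sigma$ lies in finitely many rational hyperplanes. Consider the smallest finite union of rational subspaces that contains this complement. Its maximal subspaces are proper, and they are permuted by $T(Y)$. By Definition~\ref{def:plinth}(iii), they are zero. So $\Sigma$ contains every $\xi\ne0$.

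Fix a Euclidean norm $|\cdot|$ on $A\otimes\R$. By directedness and the compactness of the unit sphere, a single $\Sigma(W)$ contains every $\xi\ne0$. By compactness again, there are $\epsilon>0$ and finitely many finite sets $F_i\subset A$ with $W\preceq x^{F_i}W$, such that every $\xi$ of norm one is at least $\epsilon$ on some $F_i$. Apply this to $\xi=-\langle a,\cdot\rangle/|a|$, where $|a|$ is large. For $z\in F_i$ we get
\[
|a+z|^2\le|a|^2-2\epsilon|a|+|z|^2<|a|^2,
\]
while $x^aW\preceq x^{a+F_i}W$. By induction on $|a|$, we obtain $x^AW\preceq x^EW$ for a finite set $E\subset A$. So $\len x^AW<\infty$.

\textbf{Step 2.} Replace $Y$ by a non-zero $K$-submodule whose length over $C$ is finite and minimal. Call a finitely generated $C$-submodule $U\le Y$ a \emph{lattice} if $Y\preceq U$. Lattices exist, and they are closed under finite sums, finite intersections and the action of $x^A$. For lattices $U$ and $U'$, put
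\[
\delta(U,U')\coloneqq\len_{\alpha-1}\big((U+U')/U\big),
\]
and write $U'\sqsubseteq U$ if $\delta(U,U')=0$. The function $\delta$ satisfies the triangle inequality and is invariant under $x^A$. Hence the \emph{scale}
\[
\sigma(a)\coloneqq\lim_{j\to\infty}\frac1j\,\delta(U,x^{ja}U)
\]
exists and does not depend on $U$. It satisfies $\sigma(a+b)\le\sigma(a)+\sigma(b)$ and $\sigma(ja)=j\sigma(a)$ for $j\in\N$. The next claim is the analogue of M\"oller's formula~\cite{Mol}.

\smallskip
\begin{adjustwidth}{3mm}{3mm}
\textbf{Claim.} Let $\mathcal L$ be a non-empty family of lattices that is closed under finite sums, finite intersections and the action of $x^A$. Then $\sigma(a)=\min_{U\in\mathcal L}\delta(U,x^aU)$ for each $a\in A$.
\smallskip

\noindent$\blacktriangleright$
Fix a lattice $U_0$ and put $\rk U=\delta(U_0,U)-\delta(U,U_0)$. Then $\rk U'-\rk U=\len_{\alpha-1}(U'/U)$ whenever $U\le U'$. Write $U^+=U+x^aU$ and $\delta(U)=\delta(U,x^aU)=\rk U^+-\rk U$. We have
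\[
\delta(U)+\delta(U')-\delta(U+U')-\delta(U\cap U')=\rk(U^+\cap U'^+)-\rk\big((U\cap U')^+\big)\ge0.
\]
So if $U$ and $U'$ minimize $\delta(\cdot)$ on $\mathcal L$, then $U+U'$ and $U\cap U'$ do too, and $U^+\cap U'^+\sqsubseteq(U\cap U')^+$. Taking $U'=x^aU$ gives $x^aU\sqsubseteq(U\cap x^aU)^+$ for every minimizer $U$.

Fix a minimizer $U$ and put $U_{[p,q]}=\bigcap_{i=p}^qx^{ia}U$. Applying the last relation to the minimizer $U_{[p-1,q-1]}$, we get
\[
U_{[p,q]}\sqsubseteq U_{[p-1,q]}+U_{[p,q+1]}.
\]
Start from $[i,i]$ with $0<i<j$, and repeat this until each interval contains $0$ or $j$. This shows that $x^{ia}U\sqsubseteq U+x^{ja}U$. The lattices $S_j=\sum_{i=0}^jx^{ia}U$ are minimizers, and $S_{j+1}=S_j^+$. Therefore $\delta(U,x^{ja}U)=\rk S_j-\rk S_0=j\,\delta(U)$.
\hfill$\blacktriangleleft$
\end{adjustwidth}
\smallskip

\textbf{Step 3.} We show that $\sigma=0$. By the minimality of $\len Y$, every non-zero $K$-submodule of $Y$ contains a lattice, and so it has the same scale as $Y$. For $u\in T(Y)$, the modules $Y$ and $t^uY$ therefore have the same scale. This means that $\sigma(\mu^ua)=\sigma(a)$.

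By the claim, $\tau(a)\coloneqq\sigma(a)+\sigma(-a)$ is an integer-valued seminorm on $A$. Its zero set is the intersection of $A$ with a $T(Y)$-invariant rational subspace, so it is $0$ or $A$. Suppose that it is $0$. Then for $c\in\N$, two distinct elements with $\tau\le c$ are never congruent modulo $(2c+1)A$. So $\{\tau\le c\}$ is finite, and all orbits of $T(Y)$ in $A$ are finite. This is absurd, since $\mu^u$ has infinite order for $u\ne0$. Hence $\tau=0$ and $\sigma=0$.

\textbf{Step 4.} Let $a_1,\ldots,a_n$ be a basis of $A$. Let $\mathcal L_i$ be the family of lattices $U$ such that $x^{\pm a_j}U\sqsubseteq U$ for all $j\le i$. It has the closure properties required in the claim. We show by induction that it is non-empty. Suppose $\mathcal L_{i-1}\ne\emptyset$, and put $a=a_i$. As $\sigma(a)=0$, some $U\in\mathcal L_{i-1}$ satisfies $x^aU\sqsubseteq U$. Then $\delta(U,x^{-ja}U)=j\,\delta(U,x^{-a}U)$ for all $j$, and $\sigma(-a)=0$ gives $U\in\mathcal L_i$.

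Finally, take $U\in\mathcal L_n$. Then $\dim_C(x^AU/U)\le\alpha-2$. By Theorem~\ref{thm:aus}(iv), the non-zero $K$-module $x^AU$ is finitely generated over $C$.
\end{proof}

\subsection{Three types of modules}\label{subsec:structure}
We can now describe the building blocks of all $Q$-modules. In the next theorem, the integer $\alpha$ depends on the submodule $M$.

\begin{theorem}[Structure]\label{thm:structure}
Let $(Q,H)$ be a plinth pair. Every non-zero finitely generated $Q$-module has a non-zero submodule $M$ of one of the following types.
\begin{enumerate}[nosep,label=(\Roman*)]
\item $M$ embeds in $\Ind_P^QY$, for a subgroup $P$ with $\hi(P)<\hi(Q)$ and a finitely generated $P$-module~$Y$.
\item $M$ is generated by a $K$-submodule that is finitely generated over $C$.
\item For $\alpha=\dim_CM$ and some set $J$ of size $m<k$, the module $M$ is both $H$-regular and $Q_J$-regular. Moreover, $M$ is the sum of its critical $C$-submodules, and each of these has an $m$-system.
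\end{enumerate}
\end{theorem}
\begin{proof}
Let $P$ be a normal subgroup of $Q$. In a non-zero $Q$-module, the sum of the non-zero $P$-submodules of least dimension is a $Q$-submodule, and it is pure over $P$. So we can pass to a submodule $M$ that is critical over $Q$, and pure over $C$ and over every $Q_J$. Put $\alpha=\dim_CM$.

\textbf{Case 1:} $M$ is not $K$-regular. Then $\dim_KM<\alpha+n$. Take a critical $K$-submodule $Y\le M$. If $T(Y)$ has finite index, then Proposition~\ref{prop:small} gives a submodule of type (II).

Otherwise, let $P$ be the preimage of $x^At^{T(Y)}$, so that $\hi(P)<\hi(Q)$, and let $Y_1=\Z PY$. We claim that the sum of the modules $t^uY_1$ with $u\in\Z^k/T(Y)$ is direct. If not, some $t^uY_1$ meets the sum of the others, and we take a critical $K$-submodule of the intersection. By purity it has dimension $\dim_KY$. By the Jordan--H\"older theorem it is similar both to $t^uY$ and to some $t^{u'}Y$ with $u'-u\notin T(Y)$, which is impossible. So $\Z QY\cong\Ind_P^QY_1$ is of type (I).

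\smallskip
From now on, $M$ is $K$-regular. Choose $J$ of the largest size $m$ such that $M$ is $Q_J$-regular. If $m=k$, then $M$ contains some $\Ind_C^QW$ by Lemma~\ref{lem:regular}(ii), and this is of type (I). So assume $m<k$. For $\#I=m+1$, purity gives $\dim_{Q_I}M<\alpha+\hi(Q_I/C)$. By~\eqref{eq:ind} and Lemma~\ref{lem:regular}(iii), every critical $C$-submodule of $M$ then has an $m$-system.

\textbf{Case 2:} $M$ is $H$-regular. For any critical $C$-submodule $W$, the module $\Z QW$ is of type (III).

\textbf{Case 3:} $M$ is not $H$-regular. By Lemma~\ref{lem:regular}(ii), there is a critical $W$ such that $\sum_ut^uW$ is not direct. Let $X$ and $N$ be as in Proposition~\ref{prop:dependent}, and let $Q_1$ be the preimage of $x^{NA}t^{\Z^k}$. Then $Q_1$ has finite index in $Q$, and $\Z Q_1X\cong\Ind_H^{Q_1}X$. Let $Q_0$ be the normal core of $Q_1$, and let $P=H\cap Q_0$. Then $X$ is finitely generated over $P$, and
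\[
M_1\coloneqq\Z Q_0X\cong\Ind_P^{Q_0}X.
\]

It remains to pass from $Q_0$ to $Q$. Take a $Q_0$-submodule $M_2\le M$ that is maximal subject to $M_1\cap M_2=0$. Then $M_1\oplus M_2$ meets every non-zero $Q_0$-submodule of $M$. So does the intersection $M^*$ of its finitely many $Q$-translates, which is a $Q$-submodule. Hence the projection $\pi\colon M^*\to M_1$ is non-zero. Consider the $Q$-homomorphism
\[
\psi\colon M^*\to\Ind_{Q_0}^QM_1\cong\Ind_P^QX,\qquad y\mapsto\sum_{gQ_0\in Q/Q_0}g\otimes\pi(g^{-1}y).
\]
As a $Q_0$-module, $\psi(M^*)$ maps onto $\pi(M^*)$. Therefore
\[
\dim_Q\psi(M^*)=\dim_{Q_0}\psi(M^*)\ge\dim_{Q_0}\pi(M^*)\ge\dim_Q\Z Q\,\pi(M^*)=\dim_QM^*,
\]
where we used~\eqref{eq:ind} and the purity of $M$ over $Q$. Since $M^*$ is critical, $\psi$ is injective. So $M^*$ is of type~(I).
\end{proof}

\section{Subgroup Membership in abelian-by-polycyclic groups}\label{sec:group}

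We first solve elimination for plinth pairs, then for all pairs, and finally deduce Theorem~\ref{thm:group}. The algorithm does not need to determine the type of a module. It runs several procedures in parallel, each of which is correct whenever it halts.

\begin{proposition}\label{prop:plinth}
Elimination for a plinth pair $(Q,H)$ reduces, uniformly, to elimination for pairs $(P,P')$ with $\hi(P)<\hi(Q)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:normal}, we can compute presentations of finitely generated submodules over $C$, $K$ and $Q_J$ inside finitely presented $Q$-modules, and over $C$ inside finitely presented $H$-modules. In particular, we can test inclusions between such submodules, and compute the dimensions of their quotients. Let $y_1,\ldots,y_r\in M$ be the input. We give one procedure for each type. Each produces a presented $H$-submodule of $M$, or of a module containing $M$, in which the $y_i$ lie. This suffices by Observation~\ref{obs:reduce}(a).

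\smallskip
\textbf{Procedure I.} Search for a subgroup $P$ with $\hi(P)<\hi(Q)$, a finitely presented $P$-module $Y$, and an injective $Q$-homomorphism $M\to\Ind_P^QY$. Using Theorem~\ref{thm:known}(ii), write the images of the $y_i$ as sums of elements $hg\otimes y$, where $h\in H$, $y\in Y$, and $g$ runs over representatives of finitely many distinct double cosets $HgP$. For each $g$, compute $P_g=P\cap g^{-1}Hg$. Let $Y_g\le Y$ be the $P_g$-submodule generated by the elements $y$ that occur with $g$. Elimination for $(P,P_g)$ gives a presentation of $Y_g$. By Mackey's decomposition,
\[
\sum_g\Z H(g\otimes Y_g)\cong\bigoplus_g\Ind_{gP_gg^{-1}}^H(g\otimes Y_g),
\]
and this is the required $H$-module. The procedure halts if $M$ is of type (I).

\smallskip
\textbf{Procedure II.} Let $Y$ be the $K$-submodule generated by the generators of $M$. Look for generators of $Y$ over $C$, by repeatedly applying the generators of $K$ and their inverses until the $C$-span stops growing. If $M$ is of type (II), this process halts, because $Y$ lies in a finite sum of translates of a $K$-module that is finitely generated over $C$.

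If it halts, compute presentations of $Y$ over $K$ and over $C$, and generators of the kernel of $\Ind_K^QY\to M$. These generate a $K$-submodule $L$ that is finitely generated over $C$, and we find its generators over $C$ in the same way. Since $Q=HK$ and $H\cap K=C$, the restriction of $\Ind_K^QY$ to $H$ is $\Ind_C^HY$, and $\Z QL=\Z HL$. Thus $M\cong(\Ind_C^HY)/\Z HL$ is a presentation of $M$ over $H$.

\smallskip
\textbf{Procedure III.} Enumerate the following data: a finitely presented $H$-module $X$, a homomorphism $\varphi\colon X\to M$ with preimages of the $y_i$, a non-zero finitely generated $C$-submodule $V\le X$, a set $J$ of size $m<k$, and a finite family $(Z_I)$ of finite subsets of $\Gamma$. For each choice, compute $\alpha=\dim_CV$, a bound $s\ge\len_\alpha V$ by Lemma~\ref{lem:bound}, and the integer $d_0$ of Theorem~\ref{thm:criterion}. Accept if the following decidable conditions hold:
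\begin{enumerate}[nosep,label=(\alph*)]
\item $X$ is pure of dimension $\alpha+k$ over $H$, and $\dim_H(X/\Z HV)<\alpha+k$;
\item $\varphi$ is injective on $V$, and $\varphi(V)$ satisfies conditions (i) and (ii) of Theorem~\ref{thm:criterion} in $\Z Q\,\varphi(V)$.
\end{enumerate}
Suppose that the data are accepted. By Theorem~\ref{thm:criterion}, the composite $\Ind_C^HV\to X\to M$ is injective. So $\ker\varphi$ meets $\Z HV$ trivially, and it embeds in $X/\Z HV$. By (a), $\ker\varphi=0$, as required.

Now suppose that $M$ is of type (III). Take critical $C$-submodules $W_1,\ldots,W_q$, with $q\ge1$, whose sum contains the $y_i$. Let $X=\sum_j\Z HW_j$, and let $\varphi$ be the inclusion. As $M$ is $H$-regular, $X$ is pure of dimension $\alpha+k$, and each $\Z HW_j\cong\Ind_C^HW_j$ is critical. Choose a maximal subfamily of the $\Z HW_j$ whose sum is direct, and let $V$ be the sum of the corresponding $W_j$. Every $\Z HW_j$ meets $\Z HV$, so (a) holds. The sum $\sum_ut^uV$ is direct, $M$ is $Q_J$-regular, and taking unions of the reducers of the $W_j$ gives an $m$-system for $V$. So (b) holds, and the procedure halts.

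\smallskip
\textbf{Combining the procedures.} Running the three procedures in parallel gives a partial algorithm that is always correct, and that halts on modules of the three types. For a general $M$, enumerate the finite chains $0=M_0\le\cdots\le M_q=M$ of $Q$-submodules. For each chain, use Observation~\ref{obs:reduce}(d) to reduce the input to instances in the factors $M_i/M_{i-1}$, and apply the partial algorithm to them. Interleave the computations for all chains. Since $M$ is Noetherian, Theorem~\ref{thm:structure} gives a chain whose factors are all of the three types. So some computation halts.
\end{proof}

Up to finite index, plinth pairs are the only obstacle to subnormality.

\begin{lemma}\label{lem:chain}
Given a virtually polycyclic group $Q$ and a subgroup $H$ of infinite index, one can find a poly-$\Z$ subgroup $Q'$ of finite index and a subgroup $H'$ with $H\cap Q'\le H'\le Q'$, such that either $H'$ is normal in $Q'$ with $Q'/H'\cong\Z$, or $(Q',H')$ is a plinth pair.
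\end{lemma}
\begin{proof}
\textbf{Step 1.} We prove existence. Consider the triples $(Q',H',C)$ in which $Q'$ is poly-$\Z$ of finite index, $H'\ge H\cap Q'$ has infinite index in $Q'$, and $C\le H'$ is normal in $Q'$. Choose one that maximizes $\hi(H')$, and then $\hi(C)$. We are free to replace $Q'$ by a finite index subgroup containing $C$, intersecting $H'$ with it.

The infinite polycyclic group $Q'/C$ has a non-trivial free abelian normal subgroup. Among its non-trivial free abelian subgroups with normalizer of finite index, choose $K/C$ of least rank. We may assume that $K$ is normal in $Q'$. Then every finite index subgroup of $Q'$ acts irreducibly on $(K/C)\otimes\Q$.

If $H'\cap K$ had finite index in $K$, then $H'$ would contain the preimage of some power $(K/C)^j$ with $j\geq 1$, contrary to the maximality of $\hi(C)$. So $\hi(KH')>\hi(H')$, and $KH'$ has finite index. We may assume $Q'=KH'$. Then $H'\cap K$ is normal in $Q'$, so it equals $C$, by maximality and because $K/C$ is torsion-free.

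The kernel $C_1$ of the action of $H'$ on $K/C$ is also normal in $Q'$, so $C_1/C$ is finite. The group $H'/C_1$ is an irreducible solvable linear group, so it is virtually abelian by Mal'cev's theorem (see~\cite[Chapter~3]{LR}). Hence $H'/C$ has a free abelian subgroup $H''/C$ of finite index, and this subgroup acts faithfully. Replace $(Q',H')$ by $(KH'',H'')$. If $H''=C$, then irreducibility gives $K/C\cong\Z$. Otherwise we have a plinth pair.

\textbf{Step 2.} The subgroups can be found by enumeration. All conditions except Definition~\ref{def:plinth}(iii) can be verified by Theorem~\ref{thm:known}(i). That condition is certified by an element of $H'/C$ whose characteristic polynomial on $K/C$ is irreducible, and has no two distinct roots whose quotient is a root of unity. Such an element exists in every plinth pair. Indeed, for embeddings $\lambda\ne\lambda'$, the vectors $u$ such that $\lambda(\mu^u)/\lambda'(\mu^u)$ is a root of unity form a subgroup of $\Z^k$. This subgroup has infinite index, since no finite index subgroup of $H'/C$ lies in a proper subfield of $\K$. Finitely many subgroups of infinite index cannot cover $\Z^k$.
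\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elim}]
We use recursion on $\hi(Q)$. If $H$ has finite index, apply Observation~\ref{obs:reduce}(c) with $Q'=H$, and then Theorem~\ref{thm:known}(iii). Otherwise, find $(Q',H')$ by Lemma~\ref{lem:chain}. By Observation~\ref{obs:reduce}(b) and (c), it suffices to solve elimination for $(Q',H')$ and for $(H',H\cap Q')$. The first pair is handled by Lemma~\ref{lem:normal}, or by Proposition~\ref{prop:plinth} and recursion. The second is handled by recursion, as $\hi(H')<\hi(Q)$.
\end{proof}

We now specify the input format for Theorem~\ref{thm:group}. Let $G$ be generated by a finite set $S$, and let $M$ be an abelian normal subgroup such that $Q=G/M$ is virtually polycyclic. Take a finite presentation $\langle S\mid R\rangle$ of $Q$. The values in $G$ of the words in $R$ generate $M$ as a $Q$-module under conjugation. Since $\Z Q$ is Noetherian, $M$ has a finite presentation on these generators. The group $G$ is given by these two presentations, which determine it. A word that is trivial in $Q$ can be rewritten, by enumeration, as a product of conjugates of words in $R^{\pm1}$. This expresses it as an element of the presented module~$M$.

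\begin{proof}[Proof of Theorem~\ref{thm:group}]
Let $g_1,\ldots,g_q,g\in G$, and let $G_1=\langle g_1,\ldots,g_q\rangle$. Let $H$ be the image of $G_1$ in $Q$. If the image of $g$ is not in $H$, then $g\notin G_1$. Otherwise, after multiplying $g$ by a suitable word in the $g_i$, we may assume $g\in M$.

Compute a finite presentation of $H$ on the images of $g_1,\ldots,g_q$. Evaluating its relators at $g_1,\ldots,g_q$ gives elements $y_1,\ldots,y_r\in M$, whose normal closure in $G_1$ is $G_1\cap M$. That is,
\[
G_1\cap M=\Z Hy_1+\cdots+\Z Hy_r.
\]
By Theorem~\ref{thm:elim}, we can compute a presentation of the $H$-module generated by $g,y_1,\ldots,y_r$. In this module, Theorem~\ref{thm:known}(iii) decides whether $g$ lies in the submodule generated by $y_1,\ldots,y_r$.
\end{proof}

The proof also computes a description of the subgroup $G_1$ in the same format as $G$: a presentation of $H$, and a presentation of the $H$-module $G_1\cap M$.

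\section{Conclusion and future work}

We have shown that elimination is effective for every subgroup of a virtually polycyclic group, and deduced that Subgroup Membership is decidable in finitely generated abelian-by-polycyclic groups. Three questions remain.
\begin{enumerate}[nosep,label=(\arabic*)]
\item Our algorithm searches for a filtration whose existence is proved non-constructively, so it comes with no complexity bound. Is there a primitive recursive algorithm? A related problem is to bound the distortion of finitely generated subgroups. Theorem~\ref{thm:group} only shows that it is recursive.
\item Theorem~\ref{thm:group} and the theorem of~\cite{Dong} extend the metabelian case in different directions, and neither contains the other. A common generalization should cover the wreath products $F\wr Q$ with $F$ finite and $Q$ virtually polycyclic.
\item Lemma~\ref{lem:bound} gives only an upper bound for the length of a module. Can the length be computed exactly? In particular, is it decidable whether a module over a polycyclic group ring is critical?
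\end{enumerate}

\end{document}
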